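# Zero set structure of smooth Beltrami fields

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine, up to ambient homeomorphism, all sets which occur as zero sets of Beltrami fields of smooth Riemannian metrics. A closed subset of an oriented 3-manifold occurs if and only if it is locally contained, in suitable topological coordinates, in finitely many graphs of continuous functions $\mathbb R\to\mathbb R^2$. Every such set, in every oriented 3-manifold, is realised as the exact zero set of an eigenfield of curl with eigenvalue $+1$. In particular all tame links and graphs occur. In contrast to the real analytic case some wild knots occur as well, while Antoine's necklace and everywhere wild knots never do. We further show that in dimension three the same condition characterises the nodal sets of generalised Dirac equations and the singular sets of second order elliptic equations with smooth coefficients.

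## 1 Introduction

A divergence-free vector field $X$ on an oriented Riemannian 3-manifold is called a Beltrami field if $\operatorname{curl}X=\lambda X$ for a smooth function $\lambda$. These fields describe force-free plasmas and steady ideal fluids, and Arnold's structure theorem singles them out as the place to look for complicated steady flows [1]. Their field lines can form arbitrary links [11]. When neither $X$ nor $\lambda$ has zeros, they are governed by contact topology [12]. Here we ask which sets can be the zero set of such a field.

For real analytic fields, Gerner [15] proved that the zero set is a locally finite union of points, regular curves and tame knots. He also realised every torus knot as a zero set, for suitable analytic metrics on a toroidal shell. His structure theorem rests on semianalytic geometry and does not apply to smooth fields.

In the smooth category the known general results are measure theoretic. Bär [3, 4] showed that the zero set of a solution of a Dirac type equation in dimension three is countably 1-rectifiable and has locally finite length; see also [16] for Beltrami fields. For the singular set $\{u=0,\ du=0\}$ of a solution of a scalar elliptic equation, finiteness of the length is proved in [17, 18], and quantitative bounds in [22]. It is well known that any closed subset of a line can be such a singular set. As Bär remarks in [3], little is known about the topology of these sets.

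There has been recent progress on the side of examples. Pollard and Alexander [23] studied isolated zeros of Beltrami fields. Cardona and Kepplinger [8] prescribed finite sets of transverse zeros of curl eigenforms on closed manifolds. Chen and He [9] constructed, by varying the metric, ordinary and $\mathbb Z/2$-harmonic 1-forms whose zero sets contain Cantor sets or graphs.

In this paper we give a necessary and sufficient condition. Its necessity is a short refinement of known arguments, namely Bär's use of the Malgrange preparation theorem and the study of complex zeros of harmonic polynomials in [17, 18].

The main work lies in the converse. The set may have infinitely many crossings, accumulating at a Cantor set of branch points, and the metric has to be smooth at these points. We first realise a planar projection of the set, by solving the Cauchy problem for curl to infinite order along the plane and absorbing the error into the metric. We then resolve the crossings by arbitrarily small perturbations. Our resolution avoids new zeros only for right-handed crossings, so we show beforehand that all crossings can be made right-handed. The idea of adapting the metric to a given form goes back to Calabi [7], and to [12] for Beltrami fields. In the last step we use Eliashberg's $h$-principle, as is done in [8] for transverse zeros.

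## 2 Main results

**Conventions:** A 3-manifold is always smooth, connected, oriented, second countable and without boundary. Metrics, vector fields and coefficients are smooth. Two subsets of $M$ are *of the same type* if an orientation preserving homeomorphism of $M$ maps one onto the other. We identify $\mathbb R^3$ with $\mathbb C\times\mathbb R$, with positively oriented coordinates $(x,y,t)$ and $z=x+iy$, and we write $e_t=(0,0,1)$. A function is *flat* along a set if it vanishes there together with all its derivatives.

**Definition 2.1** (Locally braided set). A closed set $Z\subset M$ is *locally braided* if for every $p\in Z$ there are an open neighbourhood $U$, a homeomorphism $\varphi:U\to\mathbb C\times\mathbb R$ and continuous functions $z_1,\dots,z_N:\mathbb R\to\mathbb C$ with
$$\varphi(Z\cap U)\subset\{(z_j(t),t)\mid t\in\mathbb R,\ 1\le j\le N\}.$$

The graphs may intersect in an arbitrary way, and $N$ may depend on $p$. Closed subsets of locally braided sets are locally braided.

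**Theorem 2.2** (Main theorem, Classification of zero sets of smooth Beltrami fields). *Let $M$ be a 3-manifold, compact or not, and let $Z\subset M$ be closed. The following are equivalent.*

1. *$Z$ is of the same type as the zero set of a Beltrami field $X\not\equiv0$ of some metric on $M$.*
2. *$Z$ is of the same type as the zero set of a field $X\not\equiv 0$ with $\operatorname{curl}_gX=X$ for some metric $g$ on $M$.*
3. *$Z$ is locally braided.*

The metric depends on $Z$, and we make no claim about a fixed metric or about analytic metrics. We record some consequences. A point of $Z$ is an *arc point* if near it the pair $(M,Z)$ is homeomorphic to $(\mathbb R^3,\mathbb R)$.

**Corollary 2.3.** *In every 3-manifold, every tame link and every closed subset of a locally finite tame graph is of the same type as the zero set of a curl eigenfield. There are also curl eigenfields whose zero set is a wild knot.*

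**Corollary 2.4.** *Let $Z$ be a closed subset of the zero set of a Beltrami field $X\not\equiv0$.*

- *The points of $Z$ which are not arc points form a closed, totally disconnected set.*
- *For each $p\in Z$ there is an $N$ such that $p$ has arbitrarily small neighbourhoods whose boundary meets $Z$ in at most $2N$ points.*
- *If $Z$ is compact and totally disconnected, it can be covered by the interiors of finitely many disjoint, arbitrarily small tame balls.*

Thus a zero set contains neither an everywhere wild knot nor an Antoine necklace. Nor can it contain infinitely many segments issuing from one point in different directions, although such a set may be rectifiable and of finite length.

Our second result shows that the classification is not special to curl. By a *generalised Dirac equation* we mean, as in [3], an equation $(D+h)\psi=0$, where $D$ is the Dirac operator of a Dirac bundle and $h$ is an endomorphism field.

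**Theorem 2.5.** *A closed subset of a 3-manifold $M$ is locally braided if and only if it is of the same type as the zero set of a non-trivial solution of a generalised Dirac equation on $M$. This holds if and only if it is of the same type as the singular set $\{u=0,\ du=0\}$ of a non-trivial real solution of an equation*
$$\Delta_gu+v\cdot\nabla u+cu=0\tag{2.1}$$
*with smooth real coefficients on $M$.*

## 3 Proof of Theorem 2.2

The implication 2 ⇒ 1 is clear. The 1-form $\alpha$ dual to a Beltrami field solves $(d+\delta)\alpha=\lambda\star\alpha$, which is a generalised Dirac equation. Hence 1 ⇒ 3 follows from our first lemma. The remaining lemmas are the steps of the proof of 3 ⇒ 2.

**Lemma 3.1.** *The zero set of a non-trivial solution $\psi$ of a generalised Dirac equation on a 3-manifold is locally braided.*

*Proof of Lemma 3.1:* Let $p$ be a zero, and choose normal coordinates at $p$ and a real frame. By unique continuation [2, 3], $\psi$ has a non-zero homogeneous leading term $\hat\psi$. It satisfies $\hat D\hat\psi=0$ for the Dirac operator $\hat D$ with constant coefficients, so its components are harmonic polynomials.

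We claim that these components have no common factor. A homogeneous harmonic polynomial $H\ne0$ has no non-constant factor $R\ge0$. Indeed, $H=RH_1$ gives $\int_{S^2}HH_1>0$, while $H$ is orthogonal to all polynomials of lower degree. Suppose now that $\hat\psi=Q\phi$ with $Q$ real and irreducible. Then $Q$ changes sign, and $Q$ does not divide all components of $\phi$. Clifford multiplication of $\nabla Q\cdot\phi+Q\hat D\phi=0$ by $\nabla Q$ shows that $Q$ divides $|\nabla Q|^2\phi$, hence $|\nabla Q|^2$. But the real zero set of $Q$ separates $\mathbb R^3$, so it is two-dimensional, whereas $\{Q=0,\nabla Q=0\}$ has dimension at most one. This proves the claim.

The components therefore have finitely many common zeros in $\mathbb{CP}^2$. After a rotation none of them lies on the line $t=0$. By the Nullstellensatz, all monomials in $x,y$ of some large degree lie in the ideal generated by the $\hat\psi_j(x,y,0)$. By Nakayama's lemma they lie in the ideal of smooth germs generated by the $\psi_j(x,y,0)$.

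Let $\mathcal Q$ be the ring of smooth germs at $0\in\mathbb R^3$ modulo the ideal $(\psi_j)$. We have shown that $\mathcal Q/t\mathcal Q$ is finite-dimensional. By the Malgrange preparation theorem [19], $\mathcal Q$ is then a finitely generated module over the smooth germs in $t$. Apply the Cayley–Hamilton theorem to multiplication by $z$ on $\mathcal Q\otimes\mathbb C$. It gives a monic polynomial $P_t(z)$, with coefficients smooth in $t$, which lies in the complexified ideal $(\psi_j)$. So $P_t(z)=0$ at all zeros of $\psi$ near $p$.

The roots of $P_t$ can be labelled continuously in $t$. For a small disc $D$ about $0$ and a small interval $I$, no root meets $\partial D$ for $t\in I$. We keep the roots in $D$ and identify $D\times I$ with $\mathbb C\times\mathbb R$. ∎

### Normal form of braids

A *braid* is a system of continuous functions $z_1,\dots,z_N$ from a compact interval to $\mathbb C$. Their graphs are its *strands*. Strands may collide, and $T$ denotes the closed set of collision times. The braid is *generic* if $T$ is nowhere dense and contains neither end point. A *deformation* is a homotopy $z_j^s(t)$, $0\le s\le1$, such that for fixed $i,j,t$ the equality $z_i^s(t)=z_j^s(t)$ holds for all $s$ or for none.

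**Lemma 3.2.** *For every deformation there are homeomorphisms $H^s_t$ of $\mathbb C$, continuous in $(s,t,z)$, with $H^s_t(z_j^0(t))=z_j^s(t)$. They are the identity for $s=0$ and outside a fixed compact set.*

*Proof of Lemma 3.2:* By induction we may assume that $z_1,\dots,z_{N-1}$ do not depend on $s$. Put $\gamma_t(s)=z_N^s(t)$. Let $e(t)$ be the minimum of $1$ and the distance of the path $\gamma_t$ from the points $z_j(t)$, $j<N$. The function $e$ is continuous. Where it vanishes, $\gamma_t$ is constant, and we set $H^s_t=\mathrm{id}$.

On $\{e>0\}$ choose a continuous $\sigma(t)>0$ such that $|\gamma_t(s)-\gamma_t(s')|<e(t)$ whenever $|s-s'|\le\sigma(t)$. For $|a'-a|<e(t)$ the map
$$z\mapsto z+(a'-a)\max\bigl(0,\,1-|z-a|/e(t)\bigr)$$
is a homeomorphism which sends $a$ to $a'$. Let $H_t^s$ be the composition of these maps for the successive pairs of points $\gamma_t(\min(k\sigma(t),s))$, $k=0,1,\dots$. It fixes $z_1(t),\dots,z_{N-1}(t)$ and is supported in the $e(t)$-neighbourhood of $\gamma_t$. This neighbourhood shrinks to a point when $t$ tends to a zero of $e$, so $H$ is continuous. ∎

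A *crossing* is a pair of strands and a time $t_0$ with $z_i(t_0)-z_j(t_0)\in i(0,\infty)$. We call a braid *positive* if at every crossing:

- $t_0$ is not an end point;
- no third strand has the real part $\operatorname{Re}z_i(t_0)$ at time $t_0$;
- $\operatorname{Re}(z_i-z_j)$ is positive just before $t_0$ and negative just after $t_0$.

In other words, strands pass each other only counterclockwise.

**Lemma 3.3.** *Every generic braid can be deformed into a positive braid.*

*Proof of Lemma 3.3:* We use induction on $N$, the case $N=1$ being trivial. The statement for $\mathbb C$ implies the statement within any open rectangle with sides parallel to the axes, by conjugation with a product of increasing homeomorphisms.

Subtracting $z_1$ is a deformation, so let $z_1=0$. Put $R=\max_j|z_j|$. On a component $J$ of $\{R>0\}$ consider $\zeta_j=z_j/R$. It suffices to deform the $\zeta_j$ over $J$ into a positive system within the disc $|\zeta|<3$. After multiplication by $R$, these deformations extend continuously by $0$ to $\{R=0\}$, where there are no crossings.

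The points $\zeta_j(t)$ never all coincide. So we can divide $J$ into a locally finite, alternating sequence of compact intervals, called *blocks* and *gaps*, with two properties. There are no collisions over the gaps, and over each block a fixed straight line separates the strands into two non-empty groups. If $J$ contains an end point of the original interval, this point is to lie in a block.

Over a block, rotate until the line is vertical. It then cuts the square $(-2,2)^2$ into two rectangles. By induction, deform each group within its rectangle into a positive braid. The union of the two groups is positive. Extend these deformations over the gaps by the homotopy extension property, in the space of $N$ distinct points of the disc $|\zeta|<3$.

Over each gap we now have an element $\beta$ of the ordinary braid group. By Garside's theorem [14], the product of $\beta$ with sufficiently many counterclockwise full twists is a product of counterclockwise half twists of neighbouring points. Choose a continuous function $\vartheta$ on $J$ which lies in $2\pi\mathbb Z$ on the blocks and increases sufficiently over each gap. The deformation $e^{is\vartheta(t)}\zeta_j(t)$ inserts the required full twists. A final deformation over the gaps, with fixed ends, makes the system positive. ∎

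A *planar model* consists of smooth real functions $r_1\le\dots\le r_N$, constant and distinct near both end points, together with countably many disjoint compact intervals $I_k'$ in the interior, non-degenerate compact intervals $I_k\subset\operatorname{int}I_k'$ and indices $m=m(k)$. We require that all $r_j$ are constant on $I_k$, that $r_m=r_{m+1}$ on $I_k$, and that there is no other coincidence over $I'_k$.

Fix cut-off functions $0\le\chi_k\le1$, supported in $\operatorname{int}I_k'$ and equal to $1$ near $I_k$. Let $w_k:I_k\to\mathbb C\setminus(-i[0,\infty))$ be smooth, equal to $1$ near the left end and to $-1$ near the right end. For small $\eta_k>0$ the *resolved model* is obtained in two steps.

- *Opening:* replace $r_m$ by $r_m-\eta_k\chi_k$ and $r_{m+1}$ by $r_{m+1}+\eta_k\chi_k$.
- *Twisting:* over $I_k$ replace the two resulting strands $r_m\pm\eta_k$ by $r_m\pm\eta_kw_k$.

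**Lemma 3.4.** *Let a generic braid and $\varepsilon>0$ be given. There is a planar model with $\|r_j\|_{C^{2N+1}}\le\varepsilon/2$ such that, for any choice of the $w_k$ and all sufficiently small $\eta_k$, the braid can be deformed into the resolved model.*

*Proof of Lemma 3.4:* By Lemma 3.3 we may assume that the braid is positive. Project it to the $(x,t)$-plane. The crossings project to a discrete set, and their times accumulate only in $T$. Surround them by disjoint small rectangles $K_k\times J_k$ whose diameters tend to zero. We arrange that over $J_k$ the two crossing strands $z_i,z_j$ have real parts in $K_k$, that $\operatorname{Im}(z_i-z_j)>0$, and that no other strand projects into the rectangle.

Since $T$ is nowhere dense, we can choose pairwise disjoint intervals $I_k'\subset J_k\setminus T$, and $I_k\subset\operatorname{int}I_k'$. Deform the two real parts inside the rectangle so that $\operatorname{Re}(z_i-z_j)$ is positive before $I_k$, zero on $I_k$ and negative after $I_k$. Real parts now coincide only at collisions, and for the $k$-th pair over $I_k$.

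Let $\rho_1\le\dots\le\rho_N$ be the ordered real parts and $E_m=\{\rho_m=\rho_{m+1}\}$. Choose a smooth non-decreasing function $\tau$ whose derivative vanishes exactly on $T$, on the $I_k$ and on two short end intervals. These intervals are the only non-trivial fibres of $\tau$, so $E_m=\tau^{-1}(\tau(E_m))$. Choose smooth functions $g_m\ge0$ with zero set $\tau(E_m)$, and put
$$r_1=0,\qquad r_{m+1}=r_m+g_m\circ\tau .$$
After multiplying the $g_m$ by a small constant, this is a planar model with the required bound.

Define $x_j(t)=r_m(t)$ whenever $\operatorname{Re}z_j(t)=\rho_m(t)$. These functions are well defined and continuous. For each $k$ add $\eta_k\chi_kw_k$ to $x_i$ and subtract it from $x_j$, where $w_k$ is extended by constants. For small $\eta_k$ the result $\tilde z_1,\dots,\tilde z_N$ is the resolved model.

For any two strands and any time, the differences $z_p-z_q$ and $\tilde z_p-\tilde z_q$ satisfy one of three alternatives. Either both vanish, or both have non-zero real parts of the same sign, or, up to the order of $p,q$, the first lies in $i(0,\infty)$ and the second avoids $-i[0,\infty)$. Hence the linear interpolation between $z$ and $\tilde z$ is a deformation. ∎

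### Beltrami fields near a braid

We now work in $\mathbb R^3$ with the Euclidean curl. A *solution* is a pair $(X,A)$, where $A$ is a field of symmetric positive definite matrices and
$$\operatorname{curl}X=AX.\tag{3.1}$$
For the Euclidean dual $\alpha$ of $X$ and the metric $g=(\det A)A^{-1}$, equation (3.1) reads $\star_gd\alpha=\alpha$. So the $g$-dual of $\alpha$ is a curl eigenfield with eigenvalue $1$ and with the same zeros as $X$.

We write $f=X_2+iX_1$. We call $X$ *admissible* if it is nowhere a negative multiple of $e_t$. A zero of $X$ is *simple* if near it the zero set is a smooth graph over the $t$-axis and the real derivative of $f$ with respect to $z$ is invertible.

**Lemma 3.5.**

(a) *Let $A$ be given, let $\Sigma$ be a coordinate surface of some chart and let $\beta$ be a 1-form on $\Sigma$. There is a field $X$ whose dual pulls back to $\beta$ on $\Sigma$ and for which $\operatorname{curl}X-AX$ is flat along $\Sigma$. The derivatives of $X$ on $\Sigma$ are determined linearly and locally by $\beta$, and $X=0$ at points where $\beta=0$ and $d\beta=0$. If $A$ and $\beta$ depend smoothly on a parameter $\eta$, then $X$ can be chosen to do so, and to vanish for $\eta=0$ if $\beta$ does.*

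(b) *Let $X$ and $A$ be arbitrary and $E=\operatorname{curl}X-AX$. Suppose that near each zero of $X$ there is a submanifold $\Sigma$ along which $E$ is flat, with $|X|\ge c\operatorname{dist}(\cdot,\Sigma)^m$ for some $c,m>0$. Then*
$$S=\frac{EX^T+XE^T}{|X|^2}-\frac{(E\cdot X)\,XX^T}{|X|^4},\tag{3.2}$$
*extended by zero, is smooth, symmetric and flat along $\Sigma$, and $\operatorname{curl}X=(A+S)X$. If the data depend smoothly on $\eta$, with $\Sigma,c,m$ independent of $\eta$, then $S$ is smooth in $\eta$ as well.*

*Proof of Lemma 3.5:* (a) This is the formal version of the Cauchy problem in [11]. Equation (3.1) keeps its form in all positively oriented coordinates, so let $\Sigma=\{y=0\}$. Its second component,
$$\partial_tX_1-\partial_xX_3=(AX)_2,\tag{3.3}$$
determines $X_2$ from $X_1,X_3$ and their tangential derivatives, because $A_{22}>0$. The other two components express $\partial_yX_1$ and $\partial_yX_3$ by $X$ and its tangential derivatives. Thus all $y$-derivatives on $\Sigma$ are determined recursively. Apply Borel's lemma, with $\eta$ as a further tangential variable, and subtract $X|_{\eta=0}$ if $\beta$ vanishes for $\eta=0$.

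(b) Clearly $SX=E$. Each derivative of $S$ is bounded by a negative power of $|X|$ times derivatives of $E$. It therefore tends to zero at $\Sigma$. ∎

By locality, the field in (a) can be cut off outside any neighbourhood of $\operatorname{supp}\beta$.

**Lemma 3.6.** *There is an $\varepsilon=\varepsilon(N)>0$ with the following property. Let $r_1,\dots,r_N$ be smooth real functions with $\|r_j\|_{C^{2N+1}}\le\varepsilon$, and put*
$$b(x,t)=\prod_{j=1}^N(x-r_j(t))^2 .$$
*Let $X$ be given by Lemma 3.5(a) for $A=\mathrm{Id}$, $\Sigma=\{y=0\}$ and $\beta=b\,dt$. Then in a neighbourhood of the strands*
$$|f|\ge|y|^{2N-1}.\tag{3.4}$$
*In this neighbourhood $X$ is admissible and vanishes exactly on the strands, and all zeros other than collision points are simple. If the data depend smoothly on a parameter, the neighbourhood can be chosen locally uniformly.*

*Proof of Lemma 3.6:* The equations $\operatorname{curl}X=X$, $\operatorname{div}X=0$ and $\Delta X+X=0$ hold to infinite order along $\Sigma$. The first two give, on $\Sigma$,
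$$X=(0,-b_x,b),\qquad f=-b_x,\qquad \partial_yf=-ib_{xx}-b_t-ib.\tag{3.5}$$
By the third, the higher $y$-derivatives of $f$ on $\Sigma$ are obtained from $f$ and $\partial_yf$ by applying powers of $-\partial_x^2-\partial_t^2-1$.

Let $B(z,t)=\prod(z-r_j(t))^2$ and $h=f+B_z$. Then $h=0$ on $\Sigma$. For $l\ge1$, $\partial_y^lh|_\Sigma$ is a universal linear combination of derivatives $\partial_x^p\partial_t^qb$ with either $q\ge1$ and $p+q\le l+1$, or $q=0$ and $p\le l-1$.

Put $\delta=\min_j|z-r_j(t)|$, and suppose $|y|>0$ and $\delta\le1$. Note that $|y|\le\delta$. Each derivative of $b$ removes at most one linear factor, and $|x-r_j|\le|z-r_j|$. Hence, for $q\le2N+1$,
$$|\partial_x^p\partial_t^qb(x,t)|\le C\varepsilon^{\min(q,1)}\,|B(z,t)|\,\delta^{-p-q}.$$
Taylor expansion of $h$ in $y$ up to order $2N$ gives
$$|h|\le C(\varepsilon+\delta^2)\frac{|y||B|}{\delta^2}+C'|y|^{2N+1},$$
where $C$ depends only on $N$. On the other hand the $r_j$ are real, so
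$$|B_z|\ge2|B|\,\Bigl|\operatorname{Im}\sum_j\frac1{z-r_j}\Bigr|\ge 2\,\frac{|y||B|}{\delta^2},\qquad \frac{|y||B|}{\delta^2}\ge|y|^{2N-1}.$$
This proves (3.4) if $C\varepsilon<1/2$ and $\delta$ is small.

So $f\neq0$ off $\Sigma$. On $\Sigma$ we have $X_3=b\ge0$, and $X=0$ exactly where $b=0$. At a point which lies on only one strand, (3.5) gives $\partial_xf=-b_{xx}\ne0$ and $\partial_yf=-ib_{xx}$. Such a zero is therefore simple. ∎

By Lemma 3.5(b), the field of Lemma 3.6 is part of a solution near the strands, with $A-\mathrm{Id}$ flat along $\Sigma$. The next lemma resolves one crossing.

**Lemma 3.7.** *Let $I$ be a compact interval and $U(x)$ a smooth function with $u_0=U(0)>0$. Let $(Y_\eta,A_\eta)$, $\eta\ge0$, be a smooth family of solutions near $\{0\}\times I$. Assume that $A_\eta-\mathrm{Id}$ is flat along $\{y=0\}$, and that the dual of $Y_\eta$ pulls back to $(x^2-\eta^2)^2U(x)\,dt$ on this plane. Then there are a path $w$ as in the twisting step, an arbitrarily small $\delta>0$ and, for small $\eta$, a smooth family of solutions $(X_\eta,\tilde A_\eta)$ such that:*

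- *it equals $(Y_\eta,A_\eta)$ for $\eta=0$, and outside a fixed compact subset of $\{|z|<\delta\}\times\operatorname{int}I$;*
- *on $\{|z|\le\delta\}\times I$ the field $X_\eta$ is admissible and vanishes exactly at $z=\pm\eta w(t)$, and for $\eta>0$ these zeros are simple.*

*Proof of Lemma 3.7:* *Choice of $w$.* Take a smooth real function, compactly supported in $\operatorname{int}I$, which in the interior of its support has the successive signs $+,-,+,-$, separated by three transversal zeros. Let $q$ be a large multiple of it, and put
$$G=1+q'+iq .$$
The curve $G$ avoids $0$ and equals $1$ near both ends of $I$. It meets the negative real axis exactly twice, both times counterclockwise. So $G=w^4$ with $w=\rho e^{i\theta}$, where $\theta$ runs from $0$ to $\pi$ and stays in $(-\pi/4,5\pi/4)$. The point of this choice is the identity
$$\operatorname{Re}(G+iG')=1.\tag{3.6}$$

*Taylor expansions.* We write $O_m$ for smooth functions of $(z,\eta,t)$ which vanish to order $m$ at $z=0$, $\eta=0$ for all $t\in I$. Suppose that $\operatorname{curl}X-X=O_m$ for all $m$. Then, with the same accuracy,
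$$2\partial_{\bar z}f=X_3-i\partial_tX_3,\qquad \partial_xX_3=\partial_tX_1-X_2,\qquad\partial_yX_3=\partial_tX_2+X_1 .$$
Hence, if $X=O_m$, the part of degree $m$ in $(z,\bar z,\eta)$ of $f$ is holomorphic in $z$, and that of $X_3$ is independent of $z$. Both are determined by their values on a real line through $z=0$. By induction on $m$ we obtain:

$(\ast)$ If $X=O_3$ on the plane $\{y=0\}$, or on the ribbon $\mathcal R=\{(se^{i\theta(t)},t)\mid s\in\mathbb R,\ t\in I\}$, then $X=O_3$ and $\nabla_zX_3=O_3$, and the cubic part of $f$ is holomorphic in $z$.

In particular $Y_0$ has $f=-4u_0z^3+O(|z|^4)$, and its third component is $O(|z|^4)$.

*Cauchy data on the ribbon.* For a complex function $F(s,t)$ put
$$\beta(F)=\operatorname{Re}F\,dt-d\operatorname{Im}F .$$
Let $X_s$ and $X_n$ be the components of $X$ in the horizontal directions $e^{i\theta}$ and $ie^{i\theta}$, so that $e^{i\theta}f=X_n+iX_s$. If $X$ has the data $\beta(F)$ on $\mathcal R$ and solves (3.1) there with $A=A_\eta$, then
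$$X_s=-\operatorname{Im}F_s,\qquad X_3+s\theta'X_n=\operatorname{Re}(F+iF_t),\qquad X_n-s\theta'X_3=-\operatorname{Re}F_s .\tag{3.7}$$
The last identity is obtained by evaluating $d\beta(F)$, and it holds up to terms which are $O_m$ for all $m$. For $F=O_4$ it follows that $X=O_3$ and $e^{i\theta}f=-F_s+O_4$ on $\mathcal R$.

The dual of $Y_0$ pulls back to a form $p_1\,ds+p_2\,dt$ on $\mathcal R$, with $p_1=O(s^3)$ and $p_2=O(s^4)$. This form equals $\beta(F_0)$ for
$$\operatorname{Im}F_0=-\int_0^sp_1\,ds,\qquad \operatorname{Re}F_0=p_2+\partial_t\operatorname{Im}F_0 .$$
Thus $F_0=s^4a(s,t)$ with $a$ smooth. Comparing $e^{i\theta}f=-\partial_sF_0+O(s^4)$ with $f=-4u_0z^3+O(|z|^4)$ gives $a(0,t)=u_0e^{4i\theta}$. Define
$$F_\eta=(s^2-\eta^2\rho^2)^2\,a(s,t).$$
Near the ends of $I$ the ribbon is the plane $\{y=0\}$, with $x=\pm s$, and $a=U(x)$. So $\beta(F_\eta)$ coincides with the data of $Y_\eta$ there, and it does so everywhere for $\eta=0$.

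Let $V_\eta$ be given by Lemma 3.5(a) for $A_\eta$, $\mathcal R$ and the difference of these two forms. We choose it to vanish for $\eta=0$ and near the ends of $I$. The field $X=Y_\eta+V_\eta$ has the data $\beta(F_\eta)$. It vanishes at $z=\pm\eta w$, because $F_\eta$ vanishes there to second order. From $(\ast)$, (3.7), (3.6) and $F_\eta(0,t)=u_0\eta^4G(t)$ we get
$$f=-4u_0\,z(z^2-\eta^2w^2)+O_4,\qquad \nabla_zX_3=O_3,\qquad X_3(0,t)=u_0\eta^4 .\tag{3.8}$$

*There are no other zeros.* Let $d=\min|z\mp\eta w|$, fix a small $c_1>0$, and let $|z|$ and $\eta$ be small. By (3.8) we have the following estimates.

- If $|z|\le c_1\eta$, then $X_3\ge u_0\eta^4/2$.
- If $d\le c_1\eta$, then the derivative of $f$ is close to multiplication by $-8u_0\eta^2w^2$, relative to its size. So the zeros $\pm\eta w$ are simple and $|f|\ge c\eta^2d$.
- At all other points $|z(z^2-\eta^2w^2)|\ge c(|z|+\eta)^3$, so $|f|\ge c'(|z|+\eta)^3$.

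Hence, on $|z|\le\delta$ for some $\delta>0$, the field $X$ is admissible and
$$|X|\ge cd^4\ge c\operatorname{dist}(\cdot,\mathcal R)^4,$$
uniformly in $\eta$.

Finally put $X_\eta=Y_\eta+\chi V_\eta$, where $\chi(z)$ equals $1$ on $|z|\le\delta/2$ and is supported in $|z|<\delta$. On $\delta/2\le|z|\le\delta$ we have $f\ne0$ for $\eta=0$, hence for small $\eta$. Lemma 3.5(b), applied to $X_\eta$, $A_\eta$ and $\Sigma=\mathcal R$, gives $\tilde A_\eta=A_\eta+S$. The matrix $S$ is smooth in $\eta$ and vanishes for $\eta=0$, so $\tilde A_\eta$ is positive definite for small $\eta$. ∎

**Lemma 3.8.** *Every generic braid can be deformed into a resolved model near which there is an admissible solution $(X,A)$ vanishing exactly on the strands. All zeros other than collision points are simple. Near both end points, $X$ is as in Lemma 3.6 and $A=\mathrm{Id}+S$, with $S$ given by (3.2) for $E=\operatorname{curl}X-X$.*

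*Proof of Lemma 3.8:* Take the planar model of Lemma 3.4, with $\varepsilon$ from Lemma 3.6. Lemmas 3.6 and 3.5(b) give an admissible solution $(X^0,A^0)$ on a neighbourhood $\Omega$ of its strands, vanishing exactly on them. We may assume $A^0>\frac12\mathrm{Id}$.

Fix $k$, and let $b_\eta$ be the function $b$ of the strands obtained by opening the $k$-th pair with parameter $\eta$. Add to $X^0$ the field of Lemma 3.5(a) for the matrix $\mathrm{Id}$ and the data $(b_\eta-b_0)\,dt$. We cut it off so that it has compact support in $\Omega\cap\{t\in\operatorname{int}I_k'\}$ and keeps its derivatives on $\{y=0\}$ near the strands.

Call the sum $Y_\eta$. Near the strands Lemma 3.6 applies to it, uniformly for small $\eta$. On the rest of the support, $X^0$ is not a non-positive multiple of $e_t$, and this persists for small $\eta$. Lemma 3.5(b) therefore gives a smooth family of admissible solutions $(Y_\eta,A_\eta)$ which vanish exactly on the opened strands.

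Over $I_k$ all $r_j$ are constant. After a translation in $x$ we thus have $b_\eta=(x^2-\eta^2)^2U(x)$ there, with $U(0)>0$, and Lemma 3.7 applies. Altogether we obtain a smooth family of admissible solutions in which the $k$-th crossing is resolved for $\eta>0$. It equals $(X^0,A^0)$ for $\eta=0$, and outside a compact subset of $\Omega\cap\{t\in\operatorname{int}I_k'\}$.

Choose $\eta_k>0$ so small that Lemma 3.4 applies, that $A>\frac12\mathrm{Id}$ is preserved, and that the change of $(X,A)$ has $C^k$-norm less than $2^{-k}$. The changes for different $k$ have disjoint supports, and their sum converges in $C^\infty$. The limit is the required solution. ∎

### The global construction

A *box* is a set $D\times K$ in a positively oriented topological chart of $M$, where $D\subset\mathbb C$ is a closed disc and $K$ is a compact interval.

**Lemma 3.9.** *Let $Z\subset M$ be locally braided. There is a locally finite family of disjoint boxes, each containing a generic braid with values in $\operatorname{int}D$, with the following properties.*

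- *The part of $Z$ in a box lies on the strands, and all collision points belong to $Z$.*
- *Near the top and the bottom of a box, each strand is contained in $Z$ or disjoint from $Z$.*
- *The rest of $Z$ is a locally finite, disjoint union of locally flat arcs, each joining the top of a box to the bottom of a box.*

*Proof of Lemma 3.9:* Consider a chart as in Definition 2.1. After complex conjugation, if necessary, it is positively oriented. We first improve its strands.

For $j=2,\dots,N$ in turn let $O=\bigcup_{i<j}\operatorname{int}\{z_i=z_j\}$, and replace $z_j$ by $z_j+c\min(1,\operatorname{dist}(t,\mathbb R\setminus O))$. The strands still cover $Z$. For all but countably many $c$, no set $\{z_i=z_j\}$ with $i<j$ has interior points any more. So we may assume that $T$ is nowhere dense.

Next replace each $z_j$, on the open set of times at which its strand is outside $Z$, by a locally finite polygonal approximation. We take it so fine that it stays outside $Z$ and that $z_j$ remains continuous. In general position these polygons are disjoint. So we may assume that all collision points lie in $Z$.

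Call a time *good* if it lies neither in $T$ nor in the boundary of one of the closed sets $\{t\mid(z_j(t),t)\in Z\}$. Good times form an open dense set, and points of $Z$ at good times are arc points.

Let $Z_0$ be the closed set of points of $Z$ which are not arc points. Each point of $Z$ lies inside arbitrarily small boxes whose sides miss the strands and whose top and bottom are at good times. The boundaries of these boxes miss $Z_0$, so $Z_0$ is zero-dimensional. It is therefore a locally finite, disjoint union of compact sets $Z_n$, each contained in one chart. Choose a locally finite family of disjoint neighbourhoods of the $Z_n$.

For fixed $n$, cut the relevant time interval at good times into pieces over which each strand stays inside a disc of radius $\delta$. Over each piece, whenever two of the discs meet, replace them by the smallest disc containing both. This ends with disjoint discs of radius at most $N\delta$. Keep the resulting boxes which meet $Z_n$, and shorten them slightly in time. If $\delta$ and the pieces are small, we obtain disjoint boxes in the chosen neighbourhood whose interiors cover $Z_n$.

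Outside the interiors of all these boxes, $Z$ is a locally flat 1-manifold with boundary. We cut it into compact arcs by a locally finite family of further boxes with one strand each. If an arc joins two tops, choose coordinates about one of its interior points in which it is the lower half of the two strands $z=\pm t$, and insert the corresponding box. If it joins two bottoms, use the upper half. Now every arc joins a top to a bottom. ∎

We use two classical theorems in the remaining steps.

**(T)** (Moise, Bing, Munkres [5, 20, 21].) Consider a locally finite family of disjoint boxes and a locally finite family of disjoint locally flat arcs. Suppose that the arcs meet the boxes only in their end points and are straight near these points in the charts of the boxes. Then, after an orientation preserving homeomorphism of $M$, the charts are smooth near the boxes and the arcs are smooth.

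**(H)** (Eliashberg [10], in the form [6, Theorem 1.1].) A cooriented plane field on an oriented 3-manifold which is a positive contact structure near a closed set is homotopic, relative to this set, to a positive contact structure.

**Lemma 3.10.** *Let $Z$ be locally braided. After replacing $Z$ by a set of the same type, there is an open set $W\supset Z$ which is homotopy equivalent to a graph and has an atlas whose transition maps are translations. In these coordinates there is an admissible solution $(X,A)$ on a neighbourhood of $Z$ whose zero set is $Z$.*

*Proof of Lemma 3.10:* Take the boxes of Lemma 3.9 and identify $\operatorname{int}D$ with $\mathbb C$. By Lemmas 3.8 and 3.2 there are new coordinates in the interior of each box in which the strands form a resolved model as in Lemma 3.8. Replace each box by a slightly shorter box in the new coordinates, still containing the strands. This prolongs the arcs by vertical segments. Then apply (T).

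Each arc runs from a top to a bottom, and all charts are positively oriented. So each arc is the axis of a thin tube with coordinates $(x,y,t)$ which near both ends agree with the box coordinates, up to translations in $x$ and $t$. Let $W$ be the union of the open boxes and the tubes. Let $\mathcal C\supset Z$ be the union of the strands and the arcs in $W$.

Near both ends of a tube the function $b$ is a positive multiple of $x^2$. Extend it as such along the tube, and apply Lemma 3.5(a) to $\mathrm{Id}$ and $b\,dt$. Near the ends, the resulting field has the same derivatives on $\{y=0\}$ as the fields of the boxes, so we can join them by a partition of unity. By (3.5), $X$ vanishes on the axis and the $z$-derivative of $f$ is invertible there. Hence Lemma 3.5(b) extends $A$ along the axis. We obtain an admissible solution near $\mathcal C$, with zero set $\mathcal C$ and $A>\frac12\mathrm{Id}$. All points of $\mathcal C\setminus Z$ are simple zeros.

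It remains to remove $\mathcal C\setminus Z$. Let $\gamma=\{(r(t),t)\}$ be a short arc in $\mathcal C\setminus Z$, and let $\kappa(t)\ge0$ have compact support in its interior. On the surface $y=\operatorname{Im}r(t)$ we can prescribe $\beta$ and $d\beta$ independently along $\gamma$. By (3.3) and Lemma 3.5(a) there is therefore a field $V$ such that $V=\kappa e_t$ on $\gamma$ and $\operatorname{curl}V-AV$ is flat along $\gamma$. We take $V$ compactly supported in a thin neighbourhood of $\gamma$ which misses $Z$ and in which $f$ vanishes only on $\gamma$.

For small $\eta\ge0$, the function $f$ of $X+\eta V$ still vanishes only on $\gamma$ in this neighbourhood, and $|f|\ge c\operatorname{dist}(\cdot,\gamma)$. On $\gamma$ the third component has increased by $\eta\kappa$. Lemma 3.5(b), with $\Sigma=\gamma$, gives a smooth family of admissible solutions which starts at $(X,A)$. For $\eta>0$ the zeros with $\kappa>0$ have disappeared, and no new zeros have appeared.

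Carry this out successively for functions $\kappa_1,\kappa_2,\dots$ whose positivity sets cover $\mathcal C\setminus Z$, with supports of the fields $V$ locally finite in $W\setminus Z$. Each step preserves the properties of $f$ used above. Make the $l$-th change smaller than $2^{-l}$ in $C^l$, and keep $A>\frac12\mathrm{Id}$. The limit is a smooth admissible solution with zero set $Z$. ∎

*Proof of 3 ⇒ 2:* Let $(X,A)$ be given by Lemma 3.10 on a neighbourhood $W'\subset W$ of $Z$, and let $\alpha$ be the dual of $X$. On $W'\setminus Z$ we have
$$\alpha\wedge d\alpha=(X\cdot AX)\,dx\wedge dy\wedge dt>0 .$$
Since $X$ is admissible, the forms $(1-s)\alpha+s\,dt$, $0\le s\le1$, have no zeros on $W'\setminus Z$. The manifold $M$ is parallelisable, and every map from a graph to $S^2$ is null-homotopic. So $dt$ is homotopic on $W$, through forms without zeros, to the restriction of a form without zeros on $M$. Cutting off the parameter of the combined homotopy, we obtain a 1-form on $M$ which equals $\alpha$ near $Z$ and vanishes only on $Z$.

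Apply (H) to its kernel on $M\setminus Z$, relative to the part of a small closed neighbourhood of $Z$ which lies in $M\setminus Z$. This gives a 1-form on $M$, again called $\alpha$, which is unchanged near $Z$ and satisfies $\alpha\wedge d\alpha>0$ on $M\setminus Z$.

Choose a metric $g_0$ on $M$ which is the flat metric of $W$ near $Z$. Let $X$ be the $g_0$-dual of $\alpha$ and $Y=\operatorname{curl}_{g_0}X$. On $M\setminus Z$ we have $X\cdot Y>0$, so
$$A'=\frac{YY^T}{X\cdot Y}+\mathrm{Id}-\frac{XX^T}{|X|^2}$$
is symmetric and positive definite, and $A'X=Y$. These conditions are convex. A partition of unity thus joins $A'$ with $A$ to an endomorphism field $\tilde A$ on all of $M$ with the same properties. For the metric $g=(\det\tilde A)\,g_0(\tilde A^{-1}\cdot,\cdot)$ we have $\star_gd\alpha=\alpha$. The $g$-dual of $\alpha$ is the required eigenfield, and Theorem 2.2 is proved. ∎

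*Proof of Corollaries 2.3 and 2.4:* A tame graph is locally a cone over finitely many points of $S^2$. After moving these points into the upper hemisphere, the cone lies in finitely many graphs over the $t$-axis. This gives the first statement of Corollary 2.3, and the second is Example 4.1 below.

The set $Z$ in Corollary 2.4 is locally braided. All three statements are read off from the boxes in the proof of Lemma 3.9. For the third, note that a totally disconnected set has no arc points. ∎

## 4 Proof of Theorem 2.5

The statement about Dirac equations follows from Lemma 3.1 and Theorem 2.2, since curl eigenforms solve a generalised Dirac equation. If $u$ solves (2.1), then $\psi=u+du$ satisfies
$$(d+\delta)\psi=du+v\cdot\nabla u+cu .$$
The right-hand side is a linear function of $\psi$, so singular sets are locally braided by Lemma 3.1.

For the converse we repeat the construction of Section 3. Lemmas 3.2–3.4 and 3.9 are used as they stand. A *solution* is now a pair $(u,L)$ with $L=\Delta+v\cdot\nabla+c$ and $Lu=0$. We put
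$$X=(\nabla u,u)\in\mathbb R^4,\qquad f=-u_x+iu_y,$$
and we drop the condition of admissibility. The analytic steps change as follows.

*Lemma 3.5.* We prescribe $u$ and a transversal derivative on $\Sigma$, and the equation determines all further derivatives. An error $E=Lu$ is absorbed by subtracting $EX/|X|^2$ from the coefficient vector $(v,c)$. Under the hypotheses of (b) this correction is smooth, for the same reason as before.

*Lemma 3.6.* Take $L=\Delta$ and the data $u=b$, $u_y=0$. With $\Lambda=-\partial_x^2-\partial_t^2$ we have, on $\Sigma$,
$$\partial_y^{2l}f=-\Lambda^lb_x,\qquad\partial_y^{2l+1}f=i\Lambda^{l+1}b .$$
So $h=f+B_z$ vanishes on $\Sigma$, and $\partial_y^lh|_\Sigma$ contains only terms with $q\ge1$ and $p+q=l+1$. The proof of (3.4) is unchanged. On $\Sigma$ we have $X=0$ exactly where $b=0$. At a point on a single strand $x=r(t)$,
$$\partial_xf=-b_{xx},\qquad\partial_yf=-i(1+r'^2)\,b_{xx},$$
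so this zero is simple.

*Lemma 3.7.* By Sard's theorem we can choose the large multiple in the definition of $q$ so that $\operatorname{Re}G=1+q'$ has only simple zeros. On the ribbon we use the data
$$u=\operatorname{Re}F,\qquad\partial_nu=-\operatorname{Im}F_s,$$
where $\partial_n$ is the derivative in the horizontal direction $ie^{i\theta}$. In place of $(\ast)$ we use that the lowest Taylor term of $u$ in $(z,\bar z,\eta)$ is harmonic in $z$, and hence determined by its Cauchy data on a line.

The planar solution for $\eta=0$ is $\operatorname{Re}(u_0z^4)+O(|z|^5)$. Its data on $\mathcal R$ are therefore given by a function $F_0=s^4a(s,t)$ with $a(0,t)=u_0e^{4i\theta}$. Define $F_\eta$ as before. The corresponding function $u$ vanishes together with its gradient at $z=\pm\eta w$, and
$$u=\operatorname{Re}\bigl(u_0(z^2-\eta^2w^2)^2\bigr)+O_5 .$$
Thus $f$ has the expansion in (3.8), and the two estimates for $f$ remain valid. For $|z|\le c_1\eta$ we have
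$$(u,u_t)=u_0\eta^4\bigl((\operatorname{Re}G,\operatorname{Re}G')+O(c_1^2+\eta)\bigr),$$
which has length at least $c\eta^4$. So again $|X|\ge cd^4$.

*Lemmas 3.8 and 3.10.* These now follow as before. To remove an arc $\gamma$ of $\mathcal C\setminus Z$, we add a small multiple of a function which solves the equation to infinite order along $\gamma$, equals $\kappa(t)$ on $\gamma$ and has vanishing $x$- and $y$-derivatives there. The zero set of $f$ does not change near $\gamma$, and $u$ becomes positive where $\kappa>0$.

We obtain a solution $(u,L)$ near $Z$ with singular set exactly $Z$. After shrinking the neighbourhood, extend the flat metric and the coefficients of $L$ to $M$. By the transversality theorem we can extend $u$ so that $0$ is a regular value on $M\setminus Z$. The error $Lu$ vanishes near $Z$, and $X\neq0$ off $Z$. Absorbing this error into $(v,c)$ gives an equation (2.1) on $M$, and Theorem 2.5 is proved. ∎

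**Example 4.1** (A wild knot). Take a polygonal arc from $(0,0)$ to $(0,1)$ which is knotted as a trefoil, has no horizontal edge and, apart from its end points, lies in $\{|z|<1\}\times(0,1)$. Let $N$ be the number of its edges. Each edge is contained in the graph of a continuous function from $[0,1]$ to the unit disc which vanishes at $0$ and $1$.

Stack copies of this arc, scaled by $2^{-n}$, along the $t$-axis, so that they converge to a point $p$. Close them up by a polygonal arc which leaves $p$ along the axis. The resulting knot $Z\subset\mathbb R^3$ is a classical wild knot, compare [13]. Its group maps onto the group of the connected sum of $n$ trefoils for every $n$, so it is not finitely generated.

Near $p$, the scaled copies of our $N$ functions fit together to $N$ continuous functions, which we extend by zero, and their graphs cover $Z$. All other points of $Z$ are arc points. Hence $Z$ is locally braided. Place it in a coordinate ball of any 3-manifold $M$. By Theorem 2.2, a knot of this type is the exact zero set of a field with $\operatorname{curl}_gX=X$ for a smooth metric $g$ on $M$. By [15], this field cannot be real analytic.
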